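\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ub}{\bar U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sat}{sat}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Global boundary stabilization of the isentropic Euler and Saint-Venant equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one-dimensional isentropic Euler equations with $1<\gamma\le3$, including the Saint-Venant equations, under static boundary feedback. We construct entropy solutions for bounded data of any size; shocks, vacuum and supersonic regions are allowed. We then prove that a subsonic steady state is globally exponentially stable as soon as one convex entropy is dissipated, strictly so at one end of the interval. The constants do not depend on the solution. As a consequence, every feedback satisfying the classical local condition $\varrho_2(G'(0))<1$ becomes globally stabilizing once it is saturated, and this condition is sharp. We also obtain global stability with a single controlled end, for several flows with slope and friction, and for a canal closed by a spillway. The main tool is a weak entropy whose flux has a nondegenerate global minimum at a prescribed subsonic state.
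\end{abstract}
\tableofcontents

\section{Introduction}

Canals and gas pipelines are operated from their ends, and they have motivated much of the theory of boundary stabilization for hyperbolic systems. For small smooth solutions this theory is well developed. It goes back to Greenberg and Li \cite{GL}, who damped a quasilinear wave equation at one end. It provides explicit dissipativity conditions on the boundary map, see \cite{CBA08} and the book \cite{BC}, and it covers the Saint-Venant equations on networks \cite{dH} and with slope and friction \cite{HS}. Coron, d'Andr\'ea-Novel and Bastin \cite{CAB99} proposed the physical entropy as a Lyapunov function for a canal. This function is globally defined, but its derivative is only negative semidefinite. The strict Lyapunov function that they found later \cite{CAB07} works near the steady state.

Large disturbances create shocks, and may also create supersonic or dry regions. One must then work with entropy solutions. For isentropic gas dynamics these exist for all bounded data, by the compensated compactness results of DiPerna \cite{DiP} and of Lions, Perthame, Souganidis and Tadmor \cite{LPT,LPS}. Boundary conditions are expressed by inequalities on entropy fluxes, following Dubois and LeFloch \cite{DL}; see \cite{BB,Holle,JL}. This theory supplies neither a bound on the total variation nor an $L^1$ contraction.

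Accordingly, control results for entropy solutions of gas dynamics have been obtained for small total variation. This is the case for the open-loop results \cite{BrC,Glass} and for the feedback results of Coron, Ervedoza, Ghoshal, Glass and Perrollaz \cite{CEGGP} and of Coclite, De Nitti, Garavello and Marcellini \cite{CDGM}. Kang, Meng, Oh and Vasseur \cite{KMOV} allow large perturbations of small BV solutions of inflow and outflow problems, and prove continuous dependence on bounded time intervals. Global feedback stabilization of entropy solutions is known for scalar laws \cite{Per} and, by the recent work of Bastin, Coron and Hayat \cite{BCH}, for scalar laws with positive velocities that are coupled only at the boundary (see also \cite{Dus}). The paper \cite{BCH} leaves open the case of systems coupled in the interior, and the case of velocities that vanish or change sign.

Both difficulties are present in the system studied here,
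\begin{gather}
U_t+F(U)_x=\bigl(0,S(x,U)\bigr),\qquad t>0,\ x\in(0,1),\label{sys}\\
\bigl(U(t,0),U(t,1)\bigr)\in\B,\label{bc}
\end{gather}
where $U=(\rho,m)$, $m=\rho u$, and
\[
F=(m,\Pi),\quad \Pi=\rho u^2+p(\rho),\quad p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma,\quad \theta=\frac{\gamma-1}2,\quad 1<\gamma\le3 .
\]
The constant in $p$ is a normalization. For $\gamma=2$ these are the Saint-Venant equations, and $\rho$ is the water depth. The source accounts for slope and friction:
\[
S(x,U)=\rho\bigl(g(x,\rho)-k(x,\rho)u|u|\bigr),
\]
with $g,k$ bounded and $C^1$ on $[0,1]\times[0,\infty)$, and $k\ge0$. The state space is $\mathcal U=\{\rho>0\}\cup\{(0,0)\}$, with $u=0$ at the vacuum. The Borel set $\B\subset\mathcal U^2$ describes the boundary devices and the feedback, which may couple the two ends. We write
\[
r=\rho^\theta,\quad w=u+r,\quad z=u-r,\quad \lambda_1=u-\theta r,\quad \lambda_2=u+\theta r,\quad L=|u|+r .
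\]
Thus $w,z$ are the Riemann invariants and $\lambda_1,\lambda_2$ the characteristic velocities. A set of states is called \emph{bounded} if $L$ is bounded on it. Throughout, the target $\Ub$ is a $C^1$ steady solution of \eqref{sys} which is subsonic:
\begin{equation}\label{sub}
\lambda_1(\Ub(x))<0<\lambda_2(\Ub(x)),\qquad x\in[0,1].
\end{equation}
No such condition is imposed on $U$.

\head{Existence with a nonlocal feedback.}
Theorem~\ref{thm:ex} gives a global entropy solution for every bounded initial datum, provided the boundary Riemann problem is solvable in invariant regions. The boundary condition is understood through weak traces of the entropy fluxes (Definition~\ref{def:sol}). We do not claim uniqueness; the decay estimates hold for \emph{every} entropy solution.

\head{Global exponential stability.}
Our main result, Theorem~\ref{thm:main}, states that dissipation of one convex entropy, strict at one end, implies global exponential stability. In other words, the entropy of \cite{CAB99} can be corrected into a strict Lyapunov function on the whole state space. For positive velocities the correction is the weight $e^{-\mu x}$, as in \cite{BCH}. It works because the relative entropy flux is then positive. At a subsonic state the relative flux of a uniformly convex entropy always changes sign. We construct instead a nonconvex entropy whose relative flux is positive at every other state (Theorem~\ref{thm:mult}). It plays the role of the multiplier $x\partial_x$ for the wave equation \cite{Kom}.

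\head{From local to global stabilization.}
Theorem~\ref{thm:sat} shows that the local condition of \cite{CBA08} gives global stability once the feedback is saturated, and that it cannot be weakened. Theorem~\ref{thm:one} treats a wall or a prescribed discharge at one end, and contains a large-data counterpart of the theorem of Greenberg and Li. To our knowledge, no global stabilization result by static boundary feedback was available for \eqref{sys}, even with $S=0$.

\head{Organization of the paper.}
The results are stated in Section~\ref{sec:res}. Section~\ref{sec:ent} defines the solutions, and Section~\ref{sec:ex} constructs them. Theorem~\ref{thm:mult} is proved in Section~\ref{sec:mult}, Theorem~\ref{thm:main} in Section~\ref{sec:stab}, and Theorems~\ref{thm:sat} and~\ref{thm:one} in Section~\ref{sec:app}. Two lemmas on boundary Riemann problems are proved in the appendices.

\section{Main results}\label{sec:res}

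Let $\mathcal R(x/t;V,W)$ be the solution of the Riemann problem for $U_t+F(U)_x=0$ with left state $V$ and right state $W$. We write $V\rhd W$ if it equals $V$ for $x<0$, that is, if no wave moves to the left. We write $V\lhd W$ if it equals $W$ for $x>0$.

\begin{definition}\label{def:solv}
The set $\B$ is \emph{Riemann solvable} if there are $u_*\in\R$ and $M_*>|u_*|$ such that, for all $M\ge M_*$ and with
\[
\Sigma_M=\{U\in\mathcal U;\ |u-u_*|+r\le M\},
\]
the set $\B\cap\Sigma_M^2$ is closed and, for all $X_0,X_1\in\Sigma_M$, contains a pair $(V_0,V_1)$ with $V_0\rhd X_0$ and $X_1\lhd V_1$.
\end{definition}

\begin{theorem}[Existence for the closed-loop system]\label{thm:ex}
Let $\B$ be Riemann solvable, $M\ge M_*$, and let $U^0:(0,1)\to\Sigma_M$ be measurable. Then \eqref{sys}--\eqref{bc} has an entropy solution on $(0,\infty)$ with initial datum $U^0$, in the sense of Definition~\ref{def:sol}. It satisfies $U(t,x)\in\Sigma_{M+C_0t}$ a.e., where $C_0=\|g\|_\infty+u_*^2\|k\|_\infty$.
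\end{theorem}

We measure the distance to $\Ub$ by the relative energy. With $p(\rho|\bar\rho)=p(\rho)-p(\bar\rho)-p'(\bar\rho)(\rho-\bar\rho)$, set
\begin{gather*}
e(U|\Ub)=\tfrac12\rho(u-\bar u)^2+\frac{p(\rho|\bar\rho)}{\gamma-1},\qquad
E(t)=\int_0^1e\bigl(U(t,x)|\Ub(x)\bigr)\,dx,\\
d(U|\Ub)=e(U|\Ub)+\rho\bigl(|u-\bar u|+|r-\bar r|\bigr)^3 .
\end{gather*}
On bounded sets, $e$ and $d$ are both comparable to $|U-\Ub|^2$. We denote by $E(0)$ the relative energy of $U^0$.

\begin{definition}
The system \eqref{sys}--\eqref{bc} is \emph{globally exponentially stable} if every bounded initial datum has an entropy solution on $(0,\infty)$, and if there are $C,\mu>0$ such that every entropy solution, on any interval $(0,T)$, satisfies
\begin{equation}\label{decay}
E(t)\le Ce^{-\mu t}\min\bigl\{E(0),\,t^{-\gamma/\theta}\bigr\}\qquad\text{for a.e. }t\in(0,T).
\end{equation}
\end{definition}

This is stronger than the usual notion: the time needed to reach a given energy level is bounded independently of the initial datum.

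Let $\beta=(1-\theta)/(2\theta)\ge0$, and let $\langle\cdot\rangle$ be the mean for the probability measure $c_\beta(1-s^2)^\beta ds$ on $(-1,1)$. The \emph{weak entropy} with generator $\psi$ and its flux are \cite{LPT}
\begin{equation}\label{pair}
\eta^\psi(U)=\rho\,\langle\psi(u+rs)\rangle,\qquad q^\psi(U)=\rho\,\langle(u+\theta rs)\,\psi(u+rs)\rangle .
\end{equation}
They satisfy $\nabla q^\psi=\nabla\eta^\psi DF$. The generators $1$, $\xi$ and $\xi^2/2$ give the mass, the momentum and the energy. We call $\psi$ \emph{admissible} if $\psi'$ is Lipschitz and $\psi''$ is bounded below by a positive constant. Define
\begin{align*}
\eta^\psi(U|\Ub)&=\eta^\psi(U)-\eta^\psi(\Ub)-\nabla\eta^\psi(\Ub)\cdot(U-\Ub),\\
q^\psi(U|\Ub)&=q^\psi(U)-q^\psi(\Ub)-\nabla\eta^\psi(\Ub)\cdot\bigl(F(U)-F(\Ub)\bigr),\\
R^\psi(x,U)&=\bigl(\eta^\psi_m(U)-\eta^\psi_m(\Ub)\bigr)S(x,U)-\nabla^2\eta^\psi(\Ub)\,\Ub'\cdot\bigl(F(U)-F(\Ub)\bigr),
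\end{align*}
where $\eta^\psi_m=\langle\psi'(u+rs)\rangle$. The term $R^\psi$ is the interior production of relative entropy. It vanishes when $S=0$, since $\Ub$ is then constant.

\begin{theorem}[Global exponential stability]\label{thm:main}
Assume that, for some admissible $\psi$ and some $\kappa>0$,
\begin{gather}
R^\psi(x,U)\le0,\qquad\forall x\in[0,1],\ \forall U\in\mathcal U,\label{Hint}\\
q^\psi(V_1|\Ub(1))-q^\psi(V_0|\Ub(0))\ge\kappa\,d(V_1|\Ub(1)),\qquad\forall(V_0,V_1)\in\B.\label{Hbd}
\end{gather}
Then there are $C,\mu>0$ such that every entropy solution satisfies \eqref{decay}. In particular, if $\B$ is Riemann solvable, the system \eqref{sys}--\eqref{bc} is globally exponentially stable.
\end{theorem}

\begin{remark}
Condition \eqref{Hbd} is the counterpart of the flux-dependent condition used in \cite{BCH} for the $L^1$ norm. It allows a conservative device, such as a wall, at $x=0$. For several channels coupled at their ends, it suffices to have \eqref{Hint} in each channel and the sum of the inequalities \eqref{Hbd}: one adds the Lyapunov functions of Section~\ref{sec:stab}.
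\end{remark}

The proof rests on the following property of the equations.

\begin{theorem}[An entropy with positive flux]\label{thm:mult}
For every constant subsonic state $\Ub$ there is $\varphi\in C^\infty(\R)$, with $\varphi''$ bounded, such that
\[
q^\varphi(U|\Ub)\ge d(U|\Ub),\qquad\forall U\in\mathcal U .
\]
\end{theorem}

This fails at a sonic state with $\bar\rho>0$, where the Hessian $\nabla^2\eta^\varphi DF$ of the relative flux is singular.

We now apply Theorem~\ref{thm:main} to the classical feedback laws. Let $S=0$, let $G\in C^2(\R^2;\R^2)$ with $G(0)=0$, and consider
\begin{equation}\label{G}
\begin{pmatrix}w(t,0)-\bar w\\ z(t,1)-\bar z\end{pmatrix}
=G\begin{pmatrix}w(t,1)-\bar w\\ z(t,0)-\bar z\end{pmatrix}.
\end{equation}
By \cite{CBA08}, small $H^2$ solutions decay exponentially if $\varrho_2(G'(0))<1$, where
\[
\varrho_2(K)=\inf\{|\Delta K\Delta^{-1}|_2;\ \Delta\text{ diagonal and positive}\}.
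\]
For large states \eqref{G} cannot be imposed as it stands, because the number of incoming characteristics varies. We extend it as follows. The map $F$ is a local diffeomorphism at $\Ub$. Fix any continuous $Y=(Y_w,Y_z):\R^2\to\R^2$ such that $Y(F(U))=(w-\bar w,z-\bar z)$ near $\Ub$. Let $\sat_\delta$ be the projection onto $[-\delta,\delta]$, and let $W_\delta(a,b)$ be the state with invariants $(\bar w+\sat_\delta a,\ \bar z+\sat_\delta b)$. The \emph{saturated feedback} $\B_\delta$ is the set of pairs $(V_0,V_1)$ such that
\begin{equation}\label{Bd}
\begin{gathered}
W_\delta(G_1(y),y_2)\lhd V_0,\qquad V_1\rhd W_\delta(y_1,G_2(y)),\\
\text{where }y=\bigl(Y_w(F(V_1)),Y_z(F(V_0))\bigr).
\end{gathered}
\end{equation}
Thus one measures the boundary fluxes, computes the states required by \eqref{G}, saturates them, and imposes them as Dirichlet data in the sense of \cite{DL}.

\begin{theorem}[From local to global stabilization]\label{thm:sat}
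Let $S=0$.
\begin{itemize}
\item[(i)] Assume that $\varrho_2(G'(0))<1$. For all small $\delta>0$, condition \eqref{Bd} is equivalent to \eqref{G} near $(\Ub,\Ub)$, and \eqref{sys}--\eqref{bc} with $\B=\B_\delta$ is globally exponentially stable.
\item[(ii)] Conversely, assume that $\lambda_1(\Ub)/\lambda_2(\Ub)$ is irrational. If the system is globally exponentially stable for some $\B$ that coincides with \eqref{G} near $(\Ub,\Ub)$, then $\varrho_2(G'(0))<1$.
\end{itemize}
\end{theorem}

Our last result concerns a single active end, in the following three situations.
\begin{itemize}
\item[(S1)] \emph{Fluid at rest, with any topography and friction:} $\bar u=0$ and $g=g(x)$.
\item[(S2)] \emph{Uniform or accelerating flow:} $g=g(x)$, $k=k(x)$, $\bar u>0$ and $\bar u'\ge0$. This includes $S=0$. It also includes every subsonic flow with $\bar u>0$ in a horizontal pipe with friction, for which $\bar u'=k\bar u^3/(\theta^2\bar r^2-\bar u^2)$.
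\item[(S3)] \emph{Uniform flow in a sloping canal:} $\gamma=2$, $S=\chi(\rho)(g_0\rho-k_0u|u|)$ with constants $g_0,k_0>0$, and $\Ub$ is constant with $\bar u=\sqrt{g_0\bar\rho/k_0}$. Here $\chi$ is any $C^1$ function with values in $[0,1]$ that vanishes near $0$. This is the Ch\'ezy law, switched off below an arbitrarily small depth.
\end{itemize}
At $x=0$ we prescribe the discharge, which means a wall if $\bar m=0$:
\[
\B^{\rm in}=\{V\in\mathcal U;\ m=\bar m,\ u\le\theta r\}.
\]
At $x=1$ we consider two devices. The first is the saturated form of the feedback $z-\bar z=K(w-\bar w)$, with $Y$ and $W_\delta$ defined at $\Ub(1)$:
\[
\B^{K}_\delta=\{V;\ V\rhd W_\delta(y,Ky),\ y=Y_w(F(V))\}.
\]
The second is a spillway $\Gamma=\{u=v(\rho)\}$ with $\Ub(1)\in\Gamma$. We assume that $v$ is continuous and nondecreasing, that $0\le v\le\theta r$, and that $\liminf_{\rho\to\infty}v/r>0$. An example for $\gamma=2$ is the weir law $m=c_s(\rho-\rho_s)_+^{3/2}$ with $0<c_s\le1/2$, $\rho_s\ge0$. A supersonic stream with enough momentum passes the spillway without a jump, so the possible boundary states are
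\[
\B^{\Gamma}=\Gamma\cup\{V;\ u\ge\theta r,\ m=m(W)\text{ and }\Pi\ge\Pi(W)\text{ for some }W\in\Gamma\}.
\]

\begin{theorem}[Stabilization from one end]\label{thm:one}
The system \eqref{sys}--\eqref{bc} is globally exponentially stable in each of the following cases:
\begin{itemize}
\item[(i)] (S1), (S2) or (S3) holds, $\B=\B^{\rm in}\times\B^K_\delta$, $|K|<1$, and $\delta>0$ is small;
\item[(ii)] (S2) holds and $\B=\B^{\rm in}\times\B^\Gamma$.
\end{itemize}
\end{theorem}

The source need not be small in this theorem, and case (ii) involves no saturation.

\section{Entropy solutions and boundary traces}\label{sec:ent}

From now on $c,C$ denote positive constants that may change from line to line. Differentiating \eqref{pair} twice in $(\rho,m)$ and using $2(\beta+1)\langle sf(s)\rangle=\langle(1-s^2)f'(s)\rangle$ gives
\begin{equation}\label{hess}
\nabla^2\eta^\psi=\pi_+\,dw^2+\pi_-\,dz^2,\qquad \pi_\pm=\frac\rho2\langle(1\pm s)\psi''(u+rs)\rangle .
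\end{equation}
Hence $\eta^\psi$ is convex when $\psi$ is. If $\psi$ is admissible, then $\eta^\psi$ is $C^2$ on $\{\rho>0\}$ and $c\,e\le\eta^\psi(\cdot|\Ub)\le Ce$ on $\mathcal U$. The Hessian of $q^\psi(\cdot|\Ub)$ at $\Ub$ is the symmetric matrix $\nabla^2\eta^\psi DF$, so
\begin{equation}\label{Qexp}
q^\psi(U|\Ub)=\tfrac12\bar\pi_+\bar\lambda_2(w-\bar w)^2-\tfrac12\bar\pi_-|\bar\lambda_1|(z-\bar z)^2+o(|U-\Ub|^2).
\end{equation}

We shall use the following elementary bounds, which are uniform for $\Ub$ in a compact subset of $\{\rho>0\}$:
\begin{equation}\label{size}
d\asymp|U-\Ub|^2\ \text{ near }\Ub,\qquad d\asymp1+\rho L^3\ \text{ outside a given ball around }\Ub .
\end{equation}
If $\varphi''$ is bounded, then $|F|$, $|S|$, $|q^\varphi|$ and $|\eta^\varphi_mS|$ are at most $C(1+\rho L^3)$, because $\rho\le1$ when $L\le1$. Moreover $e\le C(1+\rho L^2)$ and $\rho L^2\le L^{\gamma/\theta}$, whence
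\begin{equation}\label{super}
e+e^{1+\theta/\gamma}\le Cd .
\end{equation}

We next recall the classical facts on the Riemann problem that we need \cite{Daf,Lax,LS}. For $\rho'>0$ let
\[
\Phi(\rho,\rho')=\begin{cases}\rho^\theta-\rho'^{\,\theta},&\rho\le\rho',\\
\sqrt{(p(\rho)-p(\rho'))(1/\rho'-1/\rho)},&\rho>\rho'.\end{cases}
\]
This function increases with $\rho$, and $\Phi(\rho,\rho')\ge\rho^\theta-\rho'^{\,\theta}$.

\begin{proposition}[Riemann problem]\label{prop:R}
\leavevmode
\begin{itemize}
\item[(a)] $\mathcal R(\cdot;V,W)$ consists of a 1-wave and a 2-wave, possibly separated by vacuum. A state $U$ is joined to the left state $V$ by a 1-wave when $u=u_V-\Phi(\rho,\rho_V)$, and then $w\le w(V)$. It is joined to the right state $W$ by a 2-wave when $u=u_W+\Phi(\rho,\rho_W)$, and then $z\ge z(W)$. The wave is a Lax shock if $U$ has the larger density, and a rarefaction otherwise. The fluid crosses 1-shocks from left to right and 2-shocks from right to left. The speed of the 1-shock decreases to $-\infty$ as $\rho$ increases.
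\item[(b)] The sets $\Sigma_M$ are compact and convex. If $V,W\in\Sigma_M$, then $\mathcal R$ takes values in $\Sigma_M$, its wave speeds are at most $M+|u_*|$ in modulus, and it depends continuously in $L^1_{\rm loc}$ on $(V,W)\in\Sigma_M^2$. In particular the relations $\lhd$ and $\rhd$ are closed in $\Sigma_M^2$.
\item[(c)] The state $V'=\mathcal R(0-;V,W)$ satisfies $V\lhd V'\rhd W$, and $F(V')$ is continuous on $\Sigma_M^2$.
\item[(d)] If $\psi$ is convex and $A$ bounds the wave speeds, then
\begin{equation}\label{av}
\int_{-A}^A\eta^\psi(\mathcal R(\xi;V,W))\,d\xi\le A\bigl(\eta^\psi(V)+\eta^\psi(W)\bigr)+q^\psi(V)-q^\psi(W).
\end{equation}
Equality holds for affine $\psi$. The inequality is strict if $\psi$ is admissible and $\mathcal R$ contains a shock.
\end{itemize}
\end{proposition}

For (d), recall Lax's identity: along a shock curve $U(\tau)$ issuing from $V$, with speed $\sigma(\tau)$, the derivative of $[q]-\sigma[\eta]$ is $\dot\sigma\,\eta(V|U(\tau))$. Since $\sigma$ is strictly monotone, (d) holds for shocks of any strength.

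\begin{definition}[Entropy solution]\label{def:sol}
Let $0<T\le\infty$ and let $U^0$ be bounded. A measurable $U:(0,T)\times(0,1)\to\mathcal U$ is an \emph{entropy solution} of \eqref{sys}--\eqref{bc} with initial datum $U^0$ if there is a measurable family $(\nu_t)$ of probability measures on $\B$ with the following properties. The values of $U$ and the supports of the $\nu_t$ are bounded on bounded time intervals, and
\begin{multline}\label{weak}
\int_0^T\!\!\int_0^1\bigl(\eta^\psi(U)\phi_t+q^\psi(U)\phi_x+\eta^\psi_m(U)S(x,U)\phi\bigr)dx\,dt+\int_0^1\eta^\psi(U^0)\phi(0,x)\,dx\\
+\int_0^T\!\!\int_\B\bigl(q^\psi(V_0)\phi(t,0)-q^\psi(V_1)\phi(t,1)\bigr)d\nu_t(V_0,V_1)\,dt\ge0
\end{multline}
for all convex $\psi\in C^1(\R)$ and all nonnegative $\phi\in C^1_c([0,T)\times[0,1])$.
\end{definition}

\begin{remark}
An interior entropy solution whose strong traces exist and satisfy \eqref{bc} is a solution in this sense, with $\nu_t$ the Dirac mass at $(U(t,0),U(t,1))$. Our decay estimates therefore apply to classical and BV entropy solutions. In general $q^\psi(U)$ has weak traces \cite{CF}, and \eqref{weak} says that
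\[
q^\psi(U)(t,0)\le\int q^\psi(V_0)\,d\nu_t,\qquad q^\psi(U)(t,1)\ge\int q^\psi(V_1)\,d\nu_t,
\]
with equality for $m$ and $\Pi$. So a prescribed discharge is attained exactly, and a Dirichlet condition $V_1\rhd W$ with constant $W$ implies the boundary entropy inequalities of \cite{DL,BB}. Young measures were used to describe boundary values in \cite{JL}.
\end{remark}

Let $\psi$ be admissible. For the generators $1$ and $\xi$, \eqref{weak} is an equality, valid for test functions of any sign. Use the two components of $\phi\,\nabla\eta^\psi(\Ub(x))$ in these equalities and subtract them from \eqref{weak}. Since
\[
\bigl(q^\psi(\Ub)-\nabla\eta^\psi(\Ub)\cdot F(\Ub)\bigr)'=-\nabla^2\eta^\psi(\Ub)\Ub'\cdot F(\Ub),
\]
we obtain the relative entropy inequality of Dafermos and DiPerna (see \cite{Daf}):
\begin{multline}\label{rel}
\int_0^T\!\!\int_0^1\bigl(\eta^\psi(U|\Ub)\phi_t+q^\psi(U|\Ub)\phi_x+R^\psi\phi\bigr)dx\,dt+\int_0^1\eta^\psi(U^0|\Ub)\phi(0,x)\,dx\\
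+\int_0^T\!\!\int_\B\bigl(q^\psi(V_0|\Ub(0))\phi(t,0)-q^\psi(V_1|\Ub(1))\phi(t,1)\bigr)d\nu_t\,dt\ge0 .
\end{multline}

\section{Existence via a finite volume method}\label{sec:ex}

We prove Theorem~\ref{thm:ex} by combining the averaging argument of \cite{HLL} with the following result of \cite{DiP,LPT,LPS}.

\begin{theorem}[Compensated compactness]\label{thm:cc}
Let $(U^h)$ be a sequence with values in a fixed bounded set of states. If $\partial_t\eta^\psi(U^h)+\partial_xq^\psi(U^h)$ is relatively compact in $H^{-1}_{\rm loc}$ for every $\psi\in C^2(\R)$, then a subsequence of $(\rho^h,m^h)$ converges a.e.
\end{theorem}

\head{Step 1: the scheme.}
Divide $(0,1)$ into $N$ cells of length $h=1/N$ with centers $x_j$, and let $\tau=h^2$. Put $M_n=M+C_0n\tau$ and $A=A_n=M_n+|u_*|$. We run the scheme as long as $4A_nh\le1$, which is up to a time that tends to infinity as $h\to0$. Let $U^0_j$ be the cell averages of $U^0$.

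Suppose that $U_j=U^n_j\in\Sigma_{M_n}$ for $1\le j\le N$. Choose $(V_0^n,V_1^n)\in\B\cap\Sigma_{M_n}^2$ with $V_0^n\rhd U_1$ and $U_N\lhd V_1^n$. For a pair $(\eta,q)$ with convex $C^1$ generator, set $q_{1/2}=q(V_0^n)$, $q_{N+1/2}=q(V_1^n)$, and
\[
q_{j+1/2}=\tfrac12\bigl(q(U_j)+q(U_{j+1})\bigr)-A\bigl(\eta(U_{j+1})-\eta(U_j)\bigr),\qquad 1\le j<N .
\]
Define $F_{j+1/2}$ in the same way from the pair $(U,F)$, and let
\[
\tilde U_j=U_j-\frac\tau h\bigl(F_{j+1/2}-F_{j-1/2}\bigr).
\]
Finally, $U_j^{n+1}$ is obtained from $\tilde U_j$ by keeping $\rho$ fixed and solving $\dot u=g(x_j,\rho)-k(x_j,\rho)u|u|$ for a time $\tau$. The vacuum is left unchanged.

\head{Step 2: bounds and entropy inequalities.}
At an interior interface, let $U^*$ be the mean of $\mathcal R(\cdot;U_j,U_{j+1})$ over $(-A,A)$. Let $\hat U=(U_j+U_{j+1})/2$ and
\[
J_{j+1/2}=\tfrac12\bigl(\eta(U_j)+\eta(U_{j+1})\bigr)-\eta(\hat U)\ge0 .
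\]
By \eqref{av} and Jensen's inequality,
\begin{align*}
F(U_j)-F_{j+1/2}&=A(U^*-U_j)+A(\hat U-U_j),\\
q(U_j)-q_{j+1/2}&\ge A\bigl(\eta(U^*)-\eta(U_j)\bigr)+A\bigl(\eta(\hat U)-\eta(U_j)\bigr)+AJ_{j+1/2}.
\end{align*}
The same relations hold for $F_{j+1/2}-F(U_{j+1})$ and $q_{j+1/2}-q(U_{j+1})$, with $U_{j+1}$ in place of $U_j$ on the right. At $x=0$, let $U^*$ be the mean of $\mathcal R(\cdot;V_0^n,U_1)$ over $(0,A)$. Since $V_0^n\rhd U_1$, \eqref{av} gives
\[
F_{1/2}-F(U_1)=A(U^*-U_1),\qquad q_{1/2}-q(U_1)\ge A\bigl(\eta(U^*)-\eta(U_1)\bigr).
\]
The end $x=1$ is symmetric. We put $J_{1/2}=J_{N+1/2}=0$.

As $4A\tau/h\le1$, these identities express $\tilde U_j$ as a convex combination of elements of $\Sigma_{M_n}$. During the source step $|u-u_*|$ grows at a rate of at most $C_0$, because $u|u|$ is increasing. Thus $U^{n+1}_j\in\Sigma_{M_{n+1}}$. During that step the state stays within $O(h)$ of $U^n_j$, and $\eta_mS$ is uniformly continuous on bounded sets. By convexity of $\eta$ we conclude that
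\begin{equation}\label{disc}
\frac{\eta(U_j^{n+1})-\eta(U_j^n)}\tau+\frac{q_{j+1/2}-q_{j-1/2}}h+\frac Ah\bigl(J_{j+1/2}+J_{j-1/2}\bigr)\le(\eta_mS)(x_j,U_j^n)+o(1),
\end{equation}
where $o(1)\to0$ as $h\to0$, uniformly on bounded time intervals.

\head{Step 3: passage to the limit.}
Let $U^h$ and $(V_0^h,V_1^h)$ be the piecewise constant functions defined by the scheme, and fix $T<\infty$. Summing \eqref{disc} for the energy gives $\sum_{n\tau\le T}\sum_j\tau hJ_{j+1/2}\le C_Th$. The energy is continuous and strictly convex on the compact set $\Sigma_{M+C_0T}$. Hence $U^h(t,x+h)-U^h(t,x)\to0$ in measure.

For a general convex generator, let $\eta^h$ interpolate the values $\eta(U_j^n)$, linearly in $t$ and constantly on each cell. Let $q^h$ interpolate the values $q_{j+1/2}$, linearly in $x$ and constantly on each time step. These functions are bounded, and by the above $\eta^h-\eta(U^h)$ and $q^h-q(U^h)$ tend to $0$ in $L^2((0,T)\times(0,1))$. By \eqref{disc},
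\begin{equation}\label{disc2}
\partial_t\eta^h+\partial_xq^h\le(\eta_mS)(x,U^h)+o(1).
\end{equation}
The left side is bounded in $W^{-1,\infty}$ and bounded from above, so it is locally bounded as a measure. By Murat's lemma \cite{Mur} it is relatively compact in $H^{-1}_{\rm loc}$. So is $\partial_t\eta(U^h)+\partial_xq(U^h)$. Every $C^2$ generator is a difference of two convex ones, and therefore Theorem~\ref{thm:cc} applies.

Along a diagonal subsequence, $U^h\to U$ a.e.\ on $(0,\infty)\times(0,1)$, and $(V_0^h,V_1^h)$ generates a Young measure $\nu_t$. For $t<T$ it is supported in the compact set $\B\cap\Sigma^2_{M+C_0T}$. Multiplying \eqref{disc2} by $\phi$, integrating by parts and letting $h\to0$ gives \eqref{weak}. Theorem~\ref{thm:ex} is proved.

\section{An entropy with positive flux}\label{sec:mult}

This section contains the proof of Theorem~\ref{thm:mult}. We build the flux in three nested regions. Two ingredients come from earlier work: entropies concentrated near a level set of a Riemann invariant go back to Lax \cite{Lax}, and Step 4 adapts the observation of \cite{LPT} that the generator $\xi|\xi|$ has a nonnegative flux.

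The flux $q^\psi$ is invariant under $u\to-u$, $\psi(\xi)\to-\psi(-\xi)$, so we may assume $\bar u\ge0$. Since $\theta\le1$, \eqref{sub} then gives
\[
-\bar w\le\bar z<0<\bar w .
\]
We regard all fluxes as continuous functions on the half-plane $\{z\le w\}$, whose edge $\{z=w\}$ is the vacuum. As $\rho=r^{2\beta+1}$, \eqref{pair} reads
\begin{equation}\label{kernel}
q^\psi=c_\beta\int_z^w\psi(\xi)\,\bigl(\theta\xi+(1-\theta)u\bigr)\,(w-\xi)^\beta(\xi-z)^\beta\,d\xi .
\end{equation}

\head{Step 1: the triangle with vertex $\Ub$.}
Let $\mathcal T=\{\bar z\le z\le w\le\bar w\}$. A direct computation gives
\begin{equation}\label{Pi}
\partial_w\Pi=\frac{\rho\lambda_2^2}{2\theta r}\ge0,\qquad\partial_z\Pi=-\frac{\rho\lambda_1^2}{2\theta r}\le0,
\end{equation}
and both inequalities are strict at $\Ub$. Hence $\Pi(\Ub)-\Pi>0$ on $\mathcal T\setminus\{\Ub\}$. Recall that $-\Pi$ is the flux generated by $-\xi$.

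\head{Step 2: making $\Ub$ a nondegenerate minimum.}
We cancel the gradient of $-\Pi$ at $\Ub$ by a perturbation that is small on $\mathcal T$. Fix $\omega\in C_c^\infty((-1,1))$, convex on $(-\infty,0]$, with $\omega''(0)>0$. The function
\[
\Omega(X)=\int_0^\infty\omega(-X-y)\,y^\beta dy
\]
is convex on $[0,\infty)$, with $\Omega'(0)<0<\Omega''(0)$. Therefore
\begin{equation}\label{Om}
\Omega(X)-\Omega(0)-\Omega'(0)X\ge c\min\{X,X^2\},\qquad X\ge0 .
\end{equation}
For $\eps>0$ let $q^\pm$ be the fluxes generated by
\[
\varphi^+(\xi)=\eps^{-\beta}\omega\Bigl(\frac{\xi-\bar w}\eps\Bigr),\qquad
\varphi^-(\xi)=-\eps^{-\beta}\omega\Bigl(\frac{\bar z-\xi}\eps\Bigr).
\]
Use the coordinates $a=\bar w-w$ and $b=z-\bar z$, which are nonnegative on $\mathcal T$. The substitution $\xi=w-\eps y$ in \eqref{kernel} gives
\begin{equation}\label{qplus}
q^+=\eps\,c_\beta\int_0^{2r/\eps}\omega\Bigl(-\frac a\eps-y\Bigr)y^\beta\,(\lambda_2-\theta\eps y)(2r-\eps y)^\beta\,dy .
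\end{equation}
The formula for $q^-$ is the same with $(b,-\lambda_1)$ in place of $(a,\lambda_2)$. On $\mathcal T$ the integrand of \eqref{qplus} vanishes unless $y\le1$ and $a\le\eps$. In particular $|q^\pm|\le C\eps$ on $\mathcal T$.

Let $0<\eps\le\delta\le\bar r/2$ and consider the square $0\le a,b\le\delta$. The constants in this step do not depend on $\eps$ or $\delta$. On the square, $2r-\eps y\ge\bar r/2$ for $y\le1$, so we may differentiate \eqref{qplus} under the integral. With $K_+=c_\beta\bar\lambda_2(2\bar r)^\beta>0$ we find
\begin{gather*}
\nabla q^+(0,0)=(K_+\Omega'(0),0)+O(\eps),\qquad
\partial_a^2q^+(a,0)=\frac{K_+}\eps\,\Omega''\Bigl(\frac a\eps\Bigr)+O(1),\\
|\partial_a\partial_bq^+|+|\partial_b^2q^+|\le C .
\end{gather*}
The same holds for $q^-$, with $a$ and $b$ exchanged and $K_-=c_\beta|\bar\lambda_1|(2\bar r)^\beta>0$.

By \eqref{Pi}, both derivatives of $-\Pi$ in $(a,b)$ are positive at $\Ub$. So for small $\eps$ there are numbers $A_\pm$, with positive limits as $\eps\to0$, such that the flux of
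\[
\varphi_1(\xi)=-\xi+A_+\varphi^+(\xi)+A_-\varphi^-(\xi)
\]
has zero gradient at $\Ub$. Put $f_1=q^{\varphi_1}-q^{\varphi_1}(\Ub)$. Integrating twice and using \eqref{Om}, we get
\[
f_1(a,0)\ge c\min\{a,a^2/\eps\}-Ca^2\ge(c/\delta-C)a^2,\qquad 0\le a\le\delta,
\]
and likewise for $f_1(0,b)$. The mixed derivative of $f_1$ is bounded, so on the square
\[
f_1(a,b)\ge f_1(a,0)+f_1(0,b)-Cab\ge(c/\delta-C)(a^2+b^2).
\]
Fix $\delta$ so that the last coefficient is positive. On the rest of $\mathcal T$ we have $f_1\ge\Pi(\Ub)-\Pi-C\eps$, which is positive for small $\eps$ by Step 1. The Hessian of $f_1$ at $\Ub$ has diagonal entries at least $c/\eps-C$ and bounded off-diagonal entries. We can therefore fix $\eps$ such that
\begin{equation}\label{f1}
f_1>0\text{ on }\mathcal T\setminus\{\Ub\},\qquad f_1\ge c|U-\Ub|^2\text{ in a full neighborhood of }\Ub .
\end{equation}
On the vacuum $f_1$ equals a constant $f_0$, and $f_0>0$ because $\mathcal T$ meets the vacuum.

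\head{Step 3: the triangle $\{L\le\bar w\}$.}
Let $H\in C^\infty(\R)$ be nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$, and equal to $\xi^2$ for $\xi\ge1$. Set $\varphi_2(\xi)=-H(\bar z-\xi)$. For $z\le\xi\le\bar z$,
\[
\theta\xi+(1-\theta)u\le\theta\bar z+(1-\theta)\frac{w+\bar z}2=\bar\lambda_1+\frac{1-\theta}2(w-\bar w).
\]
The right side is negative on a region $\{w\le\bar w+\delta'\}$ with $\delta'>0$. By \eqref{kernel}, $q^{\varphi_2}\ge0$ in that region, with strict inequality if $z<\bar z$ and $\rho>0$. Also $q^{\varphi_2}(\Ub)=0$.

By \eqref{f1}, the set $\{L\le\bar w,\ f_1\le0\}\setminus\{\Ub\}$ is compact, and it meets neither $\mathcal T$ nor the vacuum. Thus $q^{\varphi_2}$ has a positive lower bound on it. For large $A_2$, the function $f_2=f_1+A_2q^{\varphi_2}$ is then positive on $\{L\le\bar w\}\setminus\{\Ub\}$. It satisfies $f_2\ge f_1$ near $\Ub$, and $f_2=f_0$ on the vacuum.

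\head{Step 4: the remaining states.}
Set $\varphi_3(\xi)=H(\xi-\bar w)-H(-\xi-\bar w)$. It vanishes on $[\bar z,\bar w]$, so $q^{\varphi_3}(\Ub)=0$. With $\xi=u+rs$,
\[
q^{\varphi_3}=\theta\rho\,\langle\xi\varphi_3(\xi)\rangle+(1-\theta)\rho\,u\,\langle\varphi_3(u+rs)\rangle .
\]
Both $\varphi_3$ and $u\mapsto\langle\varphi_3(u+rs)\rangle$ are odd and nondecreasing. So both terms are nonnegative, and the first is positive if $L>\bar w$ and $\rho>0$. Moreover $|\xi|\ge L/2$ on one of the sets $\{s\ge1/2\}$, $\{s\le-1/2\}$. Hence there is $L_0$ such that
\[
q^{\varphi_3}\ge c\rho L^3\quad\text{and}\quad f_2\ge f_0-C\rho L^3\qquad\text{for }L\ge L_0 .
\]
The set $\{L\le L_0,\ f_2\le0\}\setminus\{\Ub\}$ is compact, and $q^{\varphi_3}>0$ on it. For large $A_3$, the function $f_3=f_2+A_3q^{\varphi_3}$ is therefore positive except at $\Ub$. It is at least $c|U-\Ub|^2$ near $\Ub$, and at least $f_0+\rho L^3$ for $L\ge L_0$. By \eqref{size}, $f_3\ge c\,d(\cdot|\Ub)$.

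Let $\varphi=\varphi_1+A_2\varphi_2+A_3\varphi_3$, so that $f_3=q^\varphi-q^\varphi(\Ub)$. At $\Ub$ we have $0=\nabla q^\varphi=\nabla\eta^\varphi DF$, and $DF(\Ub)$ is invertible. Hence $\nabla\eta^\varphi(\Ub)=0$ and $f_3=q^\varphi(\cdot|\Ub)$. Multiplying $\varphi$ by a constant proves Theorem~\ref{thm:mult}.

\section{Global exponential stability}\label{sec:stab}

We turn to Theorem~\ref{thm:main}. In this section all relative quantities are taken with respect to $\Ub(x)$.

\head{Step 1: dependence on $x$.}
Fix $x_0\in[0,1]$ and let $\varphi$ be given by Theorem~\ref{thm:mult} for $\Ub(x_0)$. For $x$ near $x_0$, the Hessian of $q^\varphi(\cdot|\Ub(x))$ is uniformly positive definite on a fixed ball around $\Ub(x_0)$, and this function vanishes at $\Ub(x)$ together with its gradient. The difference $q^\varphi(U|\Ub(x))-q^\varphi(U|\Ub(x_0))$ is an affine function of $F(U)$ whose coefficients tend to $0$ as $x\to x_0$. It is therefore $o(1)(1+\rho L^3)$. Using the first fact inside the ball and the second outside, we get $q^\varphi(\cdot|\Ub(x))\ge c\,d$ on $\mathcal U$ for $x$ near $x_0$.

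By compactness there are finitely many smooth generators $\varphi_j$ with bounded second derivatives, and a smooth partition of unity $(\zeta_j)$ on $[0,1]$, such that
\begin{equation}\label{low}
\sum_j\zeta_j\,q^{\varphi_j}(U|\Ub)\ge d(U|\Ub),\qquad\forall x\in[0,1],\ \forall U\in\mathcal U .
\end{equation}
Next, $R^{\varphi_j}=O(|U-\Ub|^2)$ near $\Ub$. Indeed $(0,S(x,\Ub))=DF(\Ub)\Ub'$, so the part of $R^{\varphi_j}$ that is linear in $X=U-\Ub$ equals
\[
\nabla^2\eta^{\varphi_j}X\cdot DF\,\Ub'-\nabla^2\eta^{\varphi_j}\Ub'\cdot DF\,X .
\]
This vanishes because $\nabla^2\eta^{\varphi_j}DF$ is symmetric. By \eqref{size} and the growth bounds that follow it, there is $C_1>0$ such that
\begin{equation}\label{up}
\sum_j\Bigl((1+|\zeta_j'|)\,|q^{\varphi_j}(U|\Ub)|+|R^{\varphi_j}(x,U)|\Bigr)\le C_1\,d(U|\Ub)
\end{equation}
for all $x$ and $U$.

\head{Step 2: the Lyapunov function.}
Let $\Lambda(x)=e^{C_1x}-1$. Choose $\eps_0>0$ such that all the generators $\psi-\eps_0\varphi_j$ are admissible, and then $\eps>0$ with $\eps\Lambda(1)\le\min\{\eps_0,\kappa/C_1\}$. For an entropy solution $U$ define
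\begin{equation}\label{Lyap}
\V(t)=\int_0^1\Bigl(\eta^\psi(U|\Ub)-\eps\Lambda(x)\sum_j\zeta_j(x)\,\eta^{\varphi_j}(U|\Ub)\Bigr)dx,
\end{equation}
and let $\V_0$ be the same expression for $U^0$. The integrand is the convex combination
\[
\Bigl(1-\frac{\eps\Lambda}{\eps_0}\Bigr)\eta^\psi(U|\Ub)+\sum_j\frac{\eps\Lambda\zeta_j}{\eps_0}\,\eta^{\psi-\eps_0\varphi_j}(U|\Ub)
\]
of admissible relative entropies. In particular $cE\le\V\le CE$.

Let $0\le\phi\in C_c^1([0,T))$. Apply \eqref{rel} to each of these entropies, with test function $\phi(t)$ times its weight, and add the results. Since $\Lambda(0)=0$, we get
\[
\int_0^T\V\phi'\,dt+\V_0\phi(0)\ge\int_0^T\Bigl(\int_0^1I\,dx+\int_\B I_\partial\,d\nu_t\Bigr)\phi\,dt,
\]
where
\begin{align*}
I&=-R^\psi+\eps\Lambda'\sum_j\zeta_jq^{\varphi_j}(U|\Ub)+\eps\Lambda\sum_j\bigl(\zeta_j'q^{\varphi_j}(U|\Ub)+\zeta_jR^{\varphi_j}\bigr),\\
I_\partial&=q^\psi(V_1|\Ub(1))-q^\psi(V_0|\Ub(0))-\eps\Lambda(1)\sum_j\zeta_j(1)\,q^{\varphi_j}(V_1|\Ub(1)).
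\end{align*}
By \eqref{Hint}, \eqref{low} and \eqref{up}, $I\ge\eps(\Lambda'-C_1\Lambda)d=\eps C_1d$. By \eqref{Hbd} and \eqref{up}, $I_\partial\ge0$ on $\B$. Let $\alpha=\theta/\gamma$. From \eqref{super} and Jensen's inequality we obtain
\begin{equation}\label{ode}
\int_0^T\V\phi'\,dt+\V_0\phi(0)\ge c_1\int_0^T(\V+\V^{1+\alpha})\phi\,dt,
\end{equation}
with $c_1>0$ independent of $U$ and $T$.

\head{Step 3: decay.}
By \eqref{ode}, $\V$ agrees a.e.\ with a nonincreasing function such that $\V(0+)\le\V_0$ and $\V'\le-c_1(\V+\V^{1+\alpha})$ a.e. As long as $\V>0$, the functions $-\ln\V$ and $\alpha^{-1}\ln(1+\V^{-\alpha})$ are nondecreasing, with derivatives at least $c_1$ a.e. The increment of a nondecreasing function is at least the integral of its derivative. Hence
\[
\V(t)\le\V_0e^{-c_1t},\qquad \V(t)\le(e^{c_1\alpha t}-1)^{-1/\alpha}\le(c_1\alpha t)^{-1/\alpha}e^{-c_1t/2}.
\]
This is \eqref{decay} with $\mu=c_1/2$. Together with Theorem~\ref{thm:ex}, it proves Theorem~\ref{thm:main}.

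\section{Dissipativity of the feedback laws}\label{sec:app}

It remains to check the hypotheses of Theorem~\ref{thm:main} for the boundary conditions of Section~\ref{sec:res}. We use two lemmas, proved in Appendices~\ref{app:solv} and~\ref{app:dir}.

\begin{lemma}\label{lem:solv}
For $\delta>0$ small, the sets $\B_\delta$, $\B^{\rm in}\times\B^K_\delta$ and $\B^{\rm in}\times\B^\Gamma$ are Riemann solvable.
\end{lemma}

\begin{lemma}\label{lem:dir}
Let $\Ub$ be a subsonic state, $\psi$ admissible, and $Q=q^\psi(\cdot|\Ub)$.
\begin{itemize}
\item[(a)] If $V\rhd W$ and $V,W$ are near $\Ub$, then $|z(V)-z(W)|\le C|w(V)-w(W)|^2$.
\item[(b)] For every $\eps>0$ there are $c,\delta_0>0$ such that $Q(V)\ge c\,d(V|\Ub)$ whenever $V\rhd W$, $|W-\Ub|\le\delta_0$ and $|V-\Ub|\ge\eps$.
\end{itemize}
The same holds when $W\lhd V$, with $w$ and $z$ exchanged and $-Q$ in place of $Q$.
\end{lemma}

\head{Proof of Theorem~\ref{thm:sat}(i).}
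Close enough to $(\Ub,\Ub)$ the saturation is inactive. Then $V_1$ has the same invariant $w$ as its Dirichlet datum in \eqref{Bd}, and $V_0$ has the same invariant $z$ as its own. By Lemma~\ref{lem:dir}(a), \eqref{Bd} holds if and only if each state equals its datum. This is \eqref{G}.

Choose $\Delta=\mathrm{diag}(\Delta_1,\Delta_2)$ with $|\Delta G'(0)\Delta^{-1}|_2<1$. Consider admissible generators with $\psi''(\xi)=e^{n\xi}$ on $[\bar z,\bar w]$. As $n$ runs over $\R$, the ratio $\bar\pi_+/\bar\pi_-$ in \eqref{hess} takes every positive value. By \eqref{Qexp}, a multiple of one of these generators satisfies
\[
Q(V)=\Delta_1^2(w-\bar w)^2-\Delta_2^2(z-\bar z)^2+o(|V-\Ub|^2).
\]
Let $(V_0,V_1)\in\B_\delta$. We fix a small $\eps$ first, and the constants below do not depend on the small parameter $\delta$.

Suppose that both states are within $\eps$ of $\Ub$. Then $y=(w(V_1)-\bar w,z(V_0)-\bar z)$. Put $y^{\rm in}=(w(V_0)-\bar w,z(V_1)-\bar z)$. Since $|y_i-\sat_\delta y_i|\le|y_i|$, Lemma~\ref{lem:dir}(a) gives $y^{\rm in}=\sat_\delta G(y)+O(|y|^2)$, componentwise. Saturation does not increase $|\Delta\cdot|_2$. Hence, if $\eps$ is small,
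\[
Q(V_1)-Q(V_0)=|\Delta y|_2^2-|\Delta y^{\rm in}|_2^2+o(|y|^2)\ge c|y|^2\ge c\,d(V_1|\Ub).
\]

For a general pair we claim that
\begin{equation}\label{rough}
Q(V_1)\ge c\,d(V_1|\Ub)-C\delta^2,\qquad -Q(V_0)\ge c\,d(V_0|\Ub)-C\delta^2 .
\end{equation}
If $|V_1-\Ub|\ge\eps$, the first inequality follows from Lemma~\ref{lem:dir}(b). Otherwise Lemma~\ref{lem:dir}(a) gives $|z(V_1)-\bar z|\le\delta+C|w(V_1)-\bar w|^2$, and it follows from the expansion of $Q$. The second inequality is symmetric.

If one of the two states is at distance at least $\eps$ from $\Ub$, then $d(V_0|\Ub)+d(V_1|\Ub)$ has a positive lower bound. For small $\delta$ it absorbs the errors in \eqref{rough}. So \eqref{Hbd} holds on all of $\B_\delta$, and Theorem~\ref{thm:main} applies.

\head{Proof of Theorem~\ref{thm:sat}(ii).}
Let $X^0\in C_c^\infty((0,1);\R^2)$ and $T>0$. For small $\eps$, the problem \eqref{sys}, \eqref{G} with initial invariants $(\bar w,\bar z)+\eps X^0$ has a $C^1$ solution on $[0,T]$, at distance $O(\eps)$ from $\Ub$ in $C^1$ \cite{LRW}. It is an entropy solution of \eqref{sys}--\eqref{bc}. By the Arzel\`a--Ascoli theorem, $(w-\bar w,z-\bar z)/\eps$ converges uniformly to the solution $X$ of the linearized problem. Then \eqref{decay} gives
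\[
\|X(t)\|_{L^2}^2\le Ce^{-\mu t}\|X^0\|_{L^2}^2,
\]
with $C$ independent of $T$ and $X^0$. By density, the linearized problem is exponentially stable in $L^2$.

That problem is a difference equation with matrix $G'(0)$ and the rationally independent delays $1/\bar\lambda_2$ and $1/|\bar\lambda_1|$. By Silkowski's theorem \cite[Chapter 9]{HL}, its exponential stability is equivalent to $\varrho_0(G'(0))<1$. Here $\varrho_0(K)$ is the largest spectral radius of the matrices $\mathrm{diag}(e^{i\vartheta_1},e^{i\vartheta_2})K$, $\vartheta\in\R^2$. For $2\times2$ matrices $\varrho_0=\varrho_2$ \cite{CBA08}, and (ii) follows.

\head{Proof of Theorem~\ref{thm:one}.}
We first check \eqref{Hint}. In cases (S1) and (S2) take $\psi=\xi^2/2$. Writing $S=\rho\,\mathsf s$ and using the steady equations, one finds
\[
R^\psi=-\bar u'\bigl(\rho(u-\bar u)^2+p(\rho|\bar\rho)\bigr)+\rho(u-\bar u)\bigl(\mathsf s(x,U)-\mathsf s(x,\Ub)\bigr).
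\]
Both terms are nonpositive.

In case (S3) we use an entropy adapted to the source, in the spirit of \cite{CLL}. Let $\alpha_0=\sqrt{g_0/k_0}=\bar u/\bar r$, which lies in $(0,1/2)$ by \eqref{sub}. Take $\psi'(\xi)=\xi$ for $\xi\ge0$ and $\psi'(\xi)=b_0\xi$ for $\xi<0$, where $b_0>0$ is determined by $\langle\psi'(\alpha_0+s)\rangle=0$. Then $\eta^\psi_m=r\langle\psi'(u/r+s)\rangle$ has the sign of $u-\alpha_0r$, and it vanishes at $\Ub$. Since $S=\chi k_0(\alpha_0^2r^2-u|u|)$, we get $R^\psi=\eta^\psi_mS\le0$.

In all three cases we have, at $\Ub(1)$,
\begin{equation}\label{ratio}
\bar\pi_+\bar\lambda_2\ge\bar\pi_-|\bar\lambda_1| .
\end{equation}
For the energy this holds because $\pi_+=\pi_-$ and $\bar u\ge0$. In case (S3), the identity $\psi'=\xi\psi''$ and the choice of $b_0$ give $(1+\alpha_0)\bar\pi_+=(1-\alpha_0)\bar\pi_-$. So \eqref{ratio} reduces to $(1-\alpha_0)(1+2\alpha_0)\ge(1+\alpha_0)(1-2\alpha_0)$, which is true.

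Consider the end $x=0$. The set $\B^{\rm in}$ is a curve through $\Ub(0)$, parametrized by $\rho$, along which
\[
\frac{d}{d\rho}\,q^\psi(V|\Ub(0))=\bigl(\eta^\psi_m(V)-\eta^\psi_m(\Ub(0))\bigr)(\theta^2r^2-u^2).
\]
For both generators the first factor is zero or has the sign of $\bar\rho(0)-\rho$. The second factor is nonnegative. Hence $q^\psi(\cdot|\Ub(0))\le0$ on $\B^{\rm in}$.

It remains to show that $Q\ge c\,d$ at $x=1$, where we now write $\Ub=\Ub(1)$ and $Q=q^\psi(\cdot|\Ub)$. For $V\in\B^K_\delta$ near $\Ub$, Lemma~\ref{lem:dir}(a) gives $|z-\bar z|\le|K||w-\bar w|+C|w-\bar w|^2$, uniformly in small $\delta$. So $Q\ge c\,d$ there, by \eqref{Qexp} and \eqref{ratio}. Away from $\Ub$ we apply Lemma~\ref{lem:dir}(b). This proves (i).

For (ii), the relative energy flux is
\[
Q=u\,e(V|\Ub)+(u-\bar u)\bigl(p(\rho)-p(\bar\rho)\bigr).
\]
On $\Gamma$ both terms are nonnegative. Their sum is positive except at $\Ub$, and it is at least $c\,d$ near $\Ub$, since $\bar u>0$. Near $\Ub$ the set $\B^\Gamma$ reduces to $\Gamma$.

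Now fix $W\in\Gamma$ with $m(W)>0$, and parametrize the branch $\{m=m(W),\ u\ge\theta r\}$ by $\Pi$. Along it $dQ/d\Pi=u-\bar u$, and $u$ increases to $+\infty$. So $Q$ attains its minimum over $\{\Pi\ge\Pi(W)\}$ either where $u=\bar u$, or at the state $W'$ with $F(W')=F(W)$. In the first case $Q=\bar ue>0$. In the second case, either $W'=W$ is sonic and $Q(W')>0$, or $W'$ and $W$ form a stationary shock and $Q(W')>Q(W)\ge0$. Thus $Q>0$ on $\B^\Gamma\setminus\{\Ub\}$.

Finally, for large $L$ we have $u\ge cL$ on $\B^\Gamma$. Since $Q$ equals $\bar u\,p(\bar\rho)$ at the vacuum,
\[
Q=q^\psi(V)-\nabla\eta^\psi(\Ub)\cdot F(V)+\bar u\,p(\bar\rho)\ge c\rho L^3-C\rho L^2+\bar u\,p(\bar\rho)\ge c(1+\rho L^3).
\]
By \eqref{size} and the compactness of $\B^\Gamma\cap\Sigma_M$, we get $Q\ge c\,d$ on $\B^\Gamma$. Theorem~\ref{thm:one} is proved.

\section{Conclusion}

For isentropic gas dynamics and shallow water flow, the relative entropy can be corrected into a strict Lyapunov function, \eqref{Lyap}, which remains valid across shocks, sonic transitions and vacuum. Dissipative boundary conditions therefore stabilize subsonic states globally, with constants independent of the data. In the absence of sources, and for an irrational ratio of the characteristic velocities, a local feedback has a globally stabilizing extension exactly when $\varrho_2(G'(0))<1$.

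Some questions are not settled here. We have not shown that the measures $\nu_t$ of the constructed solutions are Dirac masses, nor that the decay holds in $L^\infty$. The saturation level is not explicit. Supersonic targets are not covered, and we do not know whether \eqref{Hint} can be removed for moving flows over an arbitrary topography.

\appendix
\section{Proof of Lemma~\ref{lem:solv}}\label{app:solv}

The closedness required in Definition~\ref{def:solv} follows from the definitions and Proposition~\ref{prop:R}(b). Let $X_0,X_1\in\Sigma_M$ with $M$ large.

\head{Saturated feedbacks.}
Here $u_*$ is arbitrary. Let $\mathcal W\subset\Sigma_M$ be the range of $W_\delta$, a square in the variables $(w,z)$. Given $(W_0,W_1)\in\mathcal W^2$, put
\[
V_0=\mathcal R(0-;W_0,X_0),\qquad V_1=\mathcal R(0-;X_1,W_1),
\]
and compute the two Dirichlet data in \eqref{Bd}. They depend only on $F(V_0)$ and $F(V_1)$. By Proposition~\ref{prop:R}(c), this defines a continuous map of $\mathcal W^2$ into itself, and Brouwer's theorem gives a fixed point. At that point $W_0\lhd V_0\rhd X_0$ and $X_1\lhd V_1\rhd W_1$, with $V_0,V_1\in\Sigma_M$, as required. The argument for $\B^K_\delta$ is the same, at one end.

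\head{Prescribed discharge.}
Let $V_*$ be the point of $\B^{\rm in}$ with $u=\theta r$; it is the vacuum if $\bar m=0$. Denote its density by $\rho_*$, and take for $u_*$ its velocity. On $\B^{\rm in}$ we have $\rho\ge\rho_*$ and $0\le u\le u_*$.

Suppose that $X_0$ is not the vacuum and $u_{X_0}+\Phi(\rho_*,\rho_{X_0})<u_*$. Then the curve $u=u_{X_0}+\Phi(\rho,\rho_{X_0})$ meets $\B^{\rm in}$ at a state $V_0$. The 2-wave from $V_0$ to $X_0$ has speeds at least $u(V_0)\ge0$, so $V_0\rhd X_0$. At $V_0$ we have $|u-u_*|+r=u_*-z\le u_*-z(X_0)\le M$.

Otherwise take $V_0=V_*$. If $\bar m>0$, the 1-wave is trivial or is a rarefaction starting at the speed $\lambda_1(V_*)=0$. If $\bar m=0$, the solution is trivial or is a rarefaction starting at the speed $z(X_0)\ge0$. In both cases $V_0\rhd X_0$.

\head{Spillway.}
If $X_1$ is the vacuum or $w(X_1)\le0$, take for $V_1$ the vacuum. Otherwise the 1-wave curve of $X_1$ meets $\Gamma$ at a state $W$ of positive density. We have $W\in\Sigma_M$: indeed $w(W)\le w(X_1)$, which suffices if $u(W)\ge u_*$, and $\Gamma\cap\{u<u_*\}$ is bounded. If $X_1\lhd W$, take $V_1=W$.

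If not, the wave is a shock of positive speed, because $\lambda_1(W)\le0$. Then $\lambda_1(X_1)>0$ and $0<m(X_1)<m(W)$. So there is $W'\in\Gamma$ with $m(W')=m(X_1)$ and $\rho(W')<\rho(W)$. Further along the shock curve the speed vanishes, at a state $X'$ with $F(X')=F(X_1)$ and $\rho(X')>\rho(W)$. For fixed $m$, $\Pi$ increases with $\rho$ in the subsonic region. Therefore $\Pi(W')<\Pi(X')=\Pi(X_1)$. Thus $X_1\in\B^\Gamma$, and we take $V_1=X_1$.\qed

\section{Proof of Lemma~\ref{lem:dir}}\label{app:dir}

By the symmetry $(x,u)\to(-x,-u)$ it is enough to treat $V\rhd W$.

Near $\Ub$ a nontrivial 1-wave has negative speeds. So $u_V=u_W+\Phi(\rho_V,\rho_W)$, which gives
\[
|z(V)-z(W)|\le C|r_V-r_W|^2,\qquad |w(V)-w(W)|\ge|r_V-r_W| .
\]
This proves (a).

For (b), suppose first that $W=\Ub\ne V$. Then \eqref{av} yields
\[
Q(V)\ge\int_0^A\eta^\psi\bigl(\mathcal R(\xi;V,\Ub)\,|\,\Ub\bigr)\,d\xi\ge0 .
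\]
The first inequality is strict if $\mathcal R$ contains a shock. Otherwise $\mathcal R$ is continuous and equals $V$ at $\xi=0$, so the second is strict. Hence $Q(V)>0$. The relation $\rhd$ is closed and $Q$ is continuous on each $\Sigma_M$. By compactness, (b) follows for $V$ in any given bounded set.

It remains to treat large $L(V)$, uniformly for $W$ in a small neighborhood of $\Ub$. We claim that
\begin{equation}\label{large}
u_V\ge\theta r_V\qquad\text{and}\qquad\Pi(V)\ge c .
\end{equation}
The Riemann solution contains no vacuum, since otherwise its 2-wave would start at the speed $z(W)<0$. Let $V'$ be its middle state. If $V'=V$, then $u_V=u_W+\Phi(\rho_V,\rho_W)$. So $\rho_V$ is large and $u_V\ge c\rho_V^{\gamma/2}$, which gives \eqref{large}.

If $V'\ne V$, the 1-wave has nonnegative speeds, so $\lambda_1(V)\ge0$ and $u_{V'}\ge0$. Either $\rho_{V'}\ge\rho_W$, or the 2-wave is a rarefaction and $r_{V'}=u_{V'}-z(W)\ge|z(W)|$. In both cases $p(\rho_{V'})\ge c$. If the 1-wave is a rarefaction, then $\Pi(V)\ge p(\rho_V)\ge p(\rho_{V'})$. If it is a shock, its speed satisfies $0\le\sigma<u_V$, and the Rankine--Hugoniot relations give
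\[
\Pi(V)\ge\rho_V(u_V-\sigma)^2+p(\rho_V)=\rho_{V'}(u_{V'}-\sigma)^2+p(\rho_{V'})\ge p(\rho_{V'}).
\]
This proves \eqref{large}.

Subtracting an affine function from $\psi$ does not change $Q$, so we may assume $\psi(\xi)\ge c\xi^2$. By \eqref{large} the integrand of $q^\psi(V)$ in \eqref{pair} is nonnegative, and its part $s\ge0$ gives $q^\psi(V)\ge c\rho L^3$. Also $\rho L^2\ge\Pi\ge c$. For large $L$ we conclude that
\[
Q(V)\ge c\rho L^3-C(1+\rho L^2)\ge c(1+\rho L^3),
\]
and (b) follows from \eqref{size}.\qed

\end{document}
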